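\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Singularity exponents in unbounded dimension]
{Semicontinuity of singularity exponents in unbounded dimension and non-central superconvergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dimension-free form of the Demailly--Koll\'ar semicontinuity theorem for plurisubharmonic functions of logarithmic growth. The number of variables may tend to infinity, and only convergence in law of the leading parts under Gaussian measure is assumed. We also bound the negative moments of a polynomial in real Gaussian variables by those of its leading form in complex Gaussian variables. As a consequence we solve the superconvergence problem for limits in the second Wiener chaos: if variables in a fixed chaos converge in law to a quadratic form of rank $k\le\infty$, then their densities converge in $C^\alpha$ for all $0\le\alpha<k/2-1$. The bound $k/2-1$ is optimal.
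\end{abstract}

\maketitle

\section{Introduction}

The singularities of a plurisubharmonic function $\varphi$ are measured by the integrability of $e^{-2c\varphi}$. When $\varphi=\log|P|$ for a polynomial $P$ in Gaussian variables, these integrals are negative moments, and in Malliavin calculus they control the smoothness of densities. Complex analysis gives sharp information about them in a fixed dimension. In limit theorems, however, the number of variables is unbounded. This paper studies the integrals in that regime.

\subsection{Main results and plan of the paper}

We compare a plurisubharmonic function with its leading part, deduce a semicontinuity theorem, transfer it to real variables, and apply it to Wiener chaos. The statements occupy the rest of this section. Section 2 collects lemmas. Section 3 states three propositions, which are proved in Section 4. Section 5 contains the proofs of the theorems.

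Throughout, $X$ is a standard Gaussian vector in $\R^n$, and $Z$ is a Gaussian vector in $\C^n$ with law $\gamma=\pi^{-n}e^{-|z|^2}d\vol$. Polynomials are holomorphic and may take values in any finite-dimensional Hermitian space. If $\deg P\le d$, then $P_d$ denotes the homogeneous part of degree $d$. No constant depends on $n$ or on the target space.

\subsection{A semicontinuity problem}

Demailly and Koll\'ar \cite{DK} proved the following. If plurisubharmonic functions $\varphi_j$ converge to $\varphi$ in $L^1_{loc}$, and $c$ is smaller than the complex singularity exponent $c_K(\varphi)$, then $e^{-2c\varphi_j}\to e^{-2c\varphi}$ in $L^1$ near the compact set $K$. See also Phong and Sturm \cite{PS}.

\medskip
\noindent\textbf{Problem A.} \emph{Does semicontinuity persist for Gaussian integrals when the number of variables is unbounded and convergence holds only in law?}
\medskip

The inequality of Carbery and Wright \cite{CW} is dimension-free, but it has the worst-case exponent $1/d$ for every polynomial of degree $d$. The same holds for the bounds of Glazer and Mikulincer \cite{GM} in terms of leading coefficients. Kane \cite{K} describes the structure of polynomials with poor anticoncentration.

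Let $\mathcal L(\C^n)$ be the class of plurisubharmonic functions with $\varphi\le\log^+|z|+O(1)$. For such $\varphi$, the function $\Phi(z,w)=\varphi(z/w)+\log|w|$ extends plurisubharmonically to $\C^{n+1}$, and $\rho(z)=\Phi(z,0)$ is the \emph{Robin function} of $\varphi$. If $\varphi=\frac1d\log|P|$, then $\rho=\frac1d\log|P_d|$.

\begin{Theorem}\label{t:comp}
Let $\varphi\in\mathcal L(\C^n)$ have Robin function $\rho\not\equiv-\infty$. Then
$$\PP(\varphi(Z)<t)\le\PP(\rho(Z)<t)\qquad\text{for every }t\in\R.$$
\end{Theorem}

\begin{Theorem}\label{t:semi}
Let $\varphi_j\in\mathcal L(\C^{n_j})$ have Robin functions $\rho_j\not\equiv-\infty$. Assume that $\rho_j(Z)$ converges in law to a real random variable $Y$, and put $c(Y)=\sup\{c\ge0:\E e^{-2cY}<\infty\}$.

(1) For $0<c<c(Y)$,
$$\limsup_j\E e^{-2c\varphi_j(Z)}\le\lim_j\E e^{-2c\rho_j(Z)}=\E e^{-2cY}.$$
In particular, $\liminf_j\inf_zc_z(\varphi_j)\ge c(Y)$.

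(2) If $c(Y)<\infty$, then $e^{-2c(Y)t}\,\PP(Y<t)$ has a positive lower bound for $t\le0$. Hence $\E e^{-2c(Y)Y}=\infty$.
\end{Theorem}

Both proofs rest on Berndtsson's complex Pr\'ekopa theorem \cite{B98}. The monotonicity argument for Theorem \ref{t:comp} follows an idea of Berndtsson and Lempert \cite{BL}. Part (2) of Theorem \ref{t:semi} corresponds to the finite-dimensional openness and volume theorems of \cite{B15,GZ}.

Negative moments in real variables are controlled by the complex ones.

\begin{Theorem}\label{t:real}
For $d\ge1$ and $0<s<c$ there is $C=C(d,s,c)$ such that every polynomial $P$ of degree at most $d$ satisfies
$$\big(\E|P(X)|^{-s}\big)^{1/s}\le C\big(\E|P_d(Z)|^{-2c}\big)^{1/2c}.$$
\end{Theorem}

Applying Theorems \ref{t:semi} and \ref{t:real} with an exponent between $s$ and $c$ answers Problem A for polynomials.

\begin{Corollary}\label{c:poly}
Let $P^{(j)}$ be polynomials of degree at most $d$ in any numbers of variables. Assume that $|P^{(j)}_d(Z)|^2$ converges in law to $W$, and that $\E W^{-c}<\infty$. Then for $0<s<c$,
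$$\limsup_j\E|P^{(j)}(Z)|^{-2s}<\infty,\qquad\limsup_j\E|P^{(j)}(X)|^{-s}<\infty.$$
\end{Corollary}

The example $P=z_1^d$ shows that these exponents are sharp. The hypothesis has to concern the leading forms, since $(1-z_1/j)^d\to1$ while $\E|1-Z_1/j|^{-2}=\infty$. It also has to be complex. Indeed, $X_1^2+\dots+X_k^2-X_{k+1}^2/j$ has no negative moment of order $1$, although its limit has those of all orders below $k/2$.

\subsection{The non-central superconvergence problem}

For a symmetric tensor $f\in(\R^n)^{\otimes d}$, put $p_f(z)=\langle f,z^{\otimes d}\rangle$. Let $I_d(f)$ be the polynomial in $X$ with leading form $p_f$ that is orthogonal to all polynomials of lower degree. The $d$-th \emph{Wiener chaos} is the $L^2$ closure of these variables as $n$ varies. We write $DF$ for the Malliavin derivative, which is the gradient when $n$ is finite.

On a fixed chaos, convergence in law to a nonzero limit implies $L^1$ convergence of the densities, by Nourdin and Poly \cite{NPo}. For Gaussian limits, Hu, Lu and Nualart \cite{HLN} obtained uniform convergence assuming bounds on negative moments of $|DF|$. Herry, Malicet and Poly \cite{HMP} proved that these bounds hold automatically, so that all derivatives of the densities converge. They call this \emph{superconvergence}.

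The standard non-central limits, such as the chi-square, normal product and Rosenblatt laws, have the form
\begin{equation}\label{e:limit}
F_\infty=\sigma N_0+\sum_{i\ge1}\lambda_i(N_i^2-1),\qquad\sum_i\lambda_i^2<\infty,
\end{equation}
with independent standard Gaussians $N_i$. Convergence in law to such limits is studied in \cite{NP09,APP}, and convergence of densities to a Gamma density in \cite{BD}.

\medskip
\noindent\textbf{Problem B.} \emph{Does convergence in law to \eqref{e:limit} on a fixed chaos force convergence of the densities, with all the regularity that the limit allows?}
\medskip

We do not know of Problems A and B having been published as formal conjectures. They are questions left open by \cite{DK} and \cite{HMP}.

Define the \emph{rank} $k$ of $F_\infty$ to be the number of nonzero $\lambda_i$ if $\sigma=0$, and $\infty$ if $\sigma\ne0$.

\begin{Theorem}\label{t:chaos}
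Let $d\ge2$. Let $F_j$ belong to the $d$-th Wiener chaos and converge in law to a variable \eqref{e:limit} of rank $k\ge1$. Then:

(1) $\limsup_j\E|DF_j|^{-s}<\infty$ for $0<s<k$;

(2) $\limsup_j\sup_{\xi\in\R}|\xi|^{\beta}|\E e^{i\xi F_j}|<\infty$ for $0<\beta<k/2$;

(3) for $0\le\alpha<k/2-1$, the density of $F_j$ lies in $C^\alpha(\R)$ for large $j$ and converges in that space to the density of $F_\infty$.
\end{Theorem}

For finite $k$, the characteristic function of $F_\infty$ has modulus $\prod_i(1+4\lambda_i^2\xi^2)^{-1/4}$, so (2) fails for $\beta>k/2$. The chi-square density is a multiple of $x_+^{k/2-1}e^{-x/2}$, so (3) fails for $\alpha>k/2-1$. If $k=\infty$, as for the Rosenblatt law, all derivatives converge uniformly. The case where every $\lambda_i$ vanishes is the theorem of \cite{HMP}.

\subsection{An application to normal approximation}

The method also gives a polynomial rate at which regularity appears in the Gaussian case. We do not claim that this rate is optimal.

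\begin{Theorem}\label{t:rate}
For $d\ge2$ there is $a_d>0$ with the following property. Let $F$ be in the $d$-th chaos, with $\E F^2=1$ and $\kappa=\E F^4-3$. If $1\le s\le a_d\kappa^{-1/2}$, then
$$\E|DF|^{-s}\le C(d,s),\qquad|\E e^{i\xi F}|\le C(d,s)|\xi|^{-s/3}.$$
\end{Theorem}

\section{Lemmas needed for the main theorems}

\subsection{The complex Pr\'ekopa theorem}

A domain is \emph{balanced} if it is stable under multiplication by the closed unit disc.

\begin{Lemma}[\cite{B98}, see also \cite{B06}]\label{l:B}
Let $V\subset\C\times\C^N$ be a pseudoconvex domain whose fibres $V_\tau$, $\tau\in\C$, are nonempty and balanced. Let $\psi$ be plurisubharmonic on $V$, with $\psi(\tau,e^{i\theta}z)=\psi(\tau,z)$. If the integrals are finite, then $\tau\mapsto-\log\int_{V_\tau}e^{-\psi}d\vol$ is subharmonic.
\end{Lemma}

The log-concavity in the next lemma is a known consequence; compare \cite{CE,B15}.

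\begin{Lemma}\label{l:tail}
Let $\rho\not\equiv-\infty$ be a Robin function and $G(t)=\PP(\rho(Z)<t)$. Then $G$ is positive and log-concave. If $t_1<t_2$ and $G(t_1)\le e^{-a(t_2-t_1)}G(t_2)$, then $G(t)\le e^{a(t-t_1)}$ for $t\le t_1$.
\end{Lemma}

\begin{proof}
We have $\rho(\zeta z)=\rho(z)+\log|\zeta|$. Apply Lemma \ref{l:B} to $V=\{\rho(z)<\operatorname{Re}\tau\}$ and $\psi=|z|^2$. A subharmonic function of $\operatorname{Re}\tau$ is convex, so $\log G$ is concave. Its slopes to the left of $t_1$ are therefore at least $a$, and $G(t_1)\le1$.
\end{proof}

\subsection{Polynomials in Gaussian variables}

We use hypercontractivity freely: on polynomials of bounded degree in $X$, all $L^p$ norms with $1\le p<\infty$ are equivalent, uniformly in $n$. In particular, convergence in law on a fixed chaos implies convergence of all moments \cite{NPb}.

\begin{Lemma}[\cite{CW}]\label{l:CW}
If $\deg P\le d$ and $B^2=\E|P(X)|^2>0$, then $\PP(|P(X)|\le\varepsilon)\le C_d(\varepsilon/B)^{1/d}$.
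\end{Lemma}

For vector-valued $P$, this is the scalar inequality applied to $|P(x)|^2$.

Tensors carry the Hilbert--Schmidt norm. Let $\eta(f)$ be the supremum of $\langle f,g_1\otimes g_2\otimes g_3\rangle$ over unit tensors $g_i$ of positive orders adding up to $d$. Put $\eta(f)=0$ if $d=2$. The next lemma is part of Lata{\l}a's two-sided moment estimate \cite{L}, in the form of \cite[Theorem 1.3]{AW}.

\begin{Lemma}\label{l:Lat}
For $p\ge2$ we have $p^{3/2}\eta(f)\le C_d\|I_d(f)\|_{L^p}$.
\end{Lemma}

\subsection{Parametrization of semialgebraic sets}

\begin{Lemma}[Yomdin--Gromov \cite{G}, see \cite{BN}]\label{l:YG}
Given $m,q,r$, there is $N$ with the following property. Let $E\subset[-1,1]^m$ have positive measure and be defined by two polynomial inequalities of degree at most $q$. Then $E$ is the union of the images of at most $N$ maps $(0,1)^m\to\R^m$ of class $C^r$ whose partial derivatives of order at most $r$ are bounded by $1$.
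\end{Lemma}

\subsection{Contractions of tensors}

A \emph{network} is a finite multigraph without loops, with a tensor at each vertex whose indices are the adjacent edges. Its \emph{value} is the full contraction. Merging two vertices at a time along all their common edges and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{e:net}
|\text{value}|\le\text{product of the norms of the tensors}.
\end{equation}

\begin{Lemma}\label{l:net}
Place a symmetric $d$-tensor $f$ with $\|f\|\le K$ at each of the $v$ vertices of a network. If some vertex has at least three distinct neighbours, then the value is at most $C(K,v)(\theta+\theta^{-4}\eta(f))$ in modulus, for every $\theta\in(0,1)$.
\end{Lemma}

\begin{proof}
Let $x$ be such a vertex, and let $y_1,y_2$ be two of its neighbours. View the tensor at $y_a$ as a matrix whose rows are indexed by the edges to $x$. By the singular value decomposition it equals $f'+f''$, where $f'$ has rank at most $K^2\theta^{-2}$, $f''$ has operator norm at most $\theta$, and both have norm at most $K$.

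In a term containing $f''$ at $y_a$, merging $x$ with $y_a$ gives a tensor of norm at most $K\theta$. In the remaining term, expand both copies of $f'$ into at most $K^4\theta^{-4}$ products of rank one matrices. In each product the tensor at $x$ is contracted with two unit tensors and keeps at least one free index, so it has norm at most $\eta(f)$. Now apply \eqref{e:net}.
\end{proof}

\section{Three propositions on polynomials}

\subsection{Real and complex sublevel sets}

For a polynomial $Q$ on $\C^m$, put $\|Q\|=\sup_{|y|\le1}|Q(y)|$. The first proposition is used for Theorem \ref{t:real}.

\begin{Proposition}\label{p:sub}
Given $m,q$ and $\delta>0$, there is $C$ such that for $\deg Q\le q$ and $\varepsilon>0$,
\begin{multline*}
\vol\{x\in\R^m:|x|\le\tfrac14,\ |Q(x)|\le\varepsilon\}\\
\le C\Big(1+\frac{\|Q\|}{\varepsilon}\Big)^{\delta}\vol\{y\in\C^m:|y|\le\tfrac12,\ |Q(y)|\le C\varepsilon\}^{1/2}.
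\end{multline*}
\end{Proposition}

\subsection{Decay of characteristic functions}

The second is Malliavin's integration by parts, with a cutoff chosen to keep the exponent sharp.

\begin{Proposition}\label{p:fourier}
Let $F$ be a real polynomial of degree at most $d$ with $\Var F(X)\le K$ and $\E|\nabla F(X)|^{-s}\le K$. Then for $0<\beta<s/2$,
$$|\E e^{i\xi F(X)}|\le C(d,K,s,\beta)|\xi|^{-\beta}.$$
\end{Proposition}

\subsection{The limit law of the complex gradient}

The third identifies the variable $W$ of Corollary \ref{c:poly} in the situation of Theorem \ref{t:chaos}.

\begin{Proposition}\label{p:law}
Let $d\ge2$, let $f_j\in(\R^{n_j})^{\otimes d}$ be symmetric, and assume that $I_d(f_j)$ converges in law to \eqref{e:limit}. Then a subsequence of $W_j=|\nabla p_{f_j}(Z)|^2$ converges in law to
$$W=d\sigma^2+\sum_{i\ge1}4r_i\lambda_i^2E_i,$$
where $r_i\in\{1,\dots,d-1\}$ and the $E_i$ are independent exponential variables of mean $1$.
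\end{Proposition}

\section{Proofs of the three propositions}

\subsection{Proof of Proposition \ref{p:sub}}

Let $E$ be the real set in the statement. We may assume $\vol E>0$. Fix an integer $r\ge\max(2,m/\delta)$. Constants below depend only on $m,q,r$.

By Lemma \ref{l:YG} and the area formula, there are a map $\psi:(0,1)^m\to E$ as in that lemma and a point $u_0$ with
$$|\det\psi'(u_0)|\ge\vol(E)/(2N).$$
Let $T$ be the Taylor polynomial of $\psi$ at $u_0$ of degree $r-1$. Put $h=h_0(1+\|Q\|/\varepsilon)^{-1/r}$, and let $\Delta\subset\C^m$ be the polydisc of radius $h$ about $u_0$. The coefficients of $T$ are bounded, so for a small constant $h_0<1$ we have $T(\Delta)\subset\{|y|\le\frac12\}$.

Choose a cube $I\subset(0,1)^m$ of side $h$ containing $u_0$. On $I$ we have $|\psi-T|\le Ch^r$. Since $Q$ is $C\|Q\|$-Lipschitz on $\{|y|\le\frac12\}$,
$$|Q\circ T|\le\varepsilon+C\|Q\|h^r\le C\varepsilon\quad\text{on }I.$$
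The polynomial $Q\circ T$ has degree at most $qr$. Rescaling and using the equivalence of norms on such polynomials, we get $|Q\circ T|\le C\varepsilon$ on $\Delta$. For vector-valued $Q$ we apply this after composing with unit linear functionals.

By B\'ezout's theorem, almost every fibre of $T$ has at most $r^m$ points. The submean value inequality therefore gives
$$\vol T(\Delta)\ge r^{-m}\int_\Delta|\det T'|^2\ge r^{-m}(\pi h^2)^m|\det\psi'(u_0)|^2.$$
Thus $\vol E\le Ch^{-m}(\vol T(\Delta))^{1/2}$, which proves the proposition.

\subsection{Proof of Proposition \ref{p:fourier}}

We may assume $\xi\ge1$. Put
$$\Gamma=|\nabla F|^2,\quad\nu=\nabla F/\sqrt\Gamma,\quad b=\nabla^2F(\nu,\nu),\quad LF=x\cdot\nabla F-\Delta F,$$
and let $\partial$ denote differentiation along $\nabla F$. Let $\Theta$ be the set of smooth functions that vanish on $[0,1]$ and are constant on $[2,\infty)$. For $\theta\in\Theta$, the function $\tilde\theta(u)=u\theta'(u)$ is in $\Theta$, and
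\begin{equation}\label{e:rules}
\partial\Gamma=2b\Gamma,\qquad\partial\nu=(\nabla^2F)\nu-b\nu,\qquad\partial\big(\theta(\xi\Gamma)\big)=2b\,\tilde\theta(\xi\Gamma).
\end{equation}

Let $\mathcal A$ be the linear span of the products of some $\theta(\xi\Gamma)$ with the value of a network whose tensors are among $\nu$, $\nabla^aF$ $(a\ge1)$ and $\nabla^aLF$ $(a\ge0)$. By \eqref{e:rules}, $\mathcal A$ is stable under $\partial$, since differentiating creates no loops. The norms of these tensors have all moments bounded in terms of $d$ and $K$, by hypercontractivity.

For $A\in\mathcal A$, the field $A\Gamma^{-l-1}\nabla F$ is smooth and has polynomial growth, together with its derivatives. Gaussian integration by parts against it gives
$$i\xi\,\E\big[e^{i\xi F}\Gamma^{-l}A\big]=\E\big[e^{i\xi F}\Gamma^{-l-1}\big(A\,LF-\partial A+(2l+2)bA\big)\big].$$
Start with $A_0=\chi(\xi\Gamma)$, where $\chi\in\Theta$, $0\le\chi\le1$ and $\chi=1$ on $[2,\infty)$. Iterate $l$ times, with $l\ge\beta$. By \eqref{e:net},
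$$|\E[e^{i\xi F}A_0]|\le\E\big[M(\xi\Gamma)^{-l}\mathbf 1_{\{\xi\Gamma\ge1\}}\big]\le\xi^{-\beta}\,\E[M\Gamma^{-\beta}],$$
where $M\ge0$ has all moments bounded in terms of $d,K,l$. As $2\beta<s$, H\"older's inequality bounds the last expectation. Finally,
$$\E|1-A_0|\le\PP(\xi\Gamma\le2)\le(2/\xi)^\beta\,\E\Gamma^{-\beta}.$$
Adding the two estimates finishes the proof.

\subsection{Proof of Proposition \ref{p:law}}

We drop the index $j$ and write $F=I_d(f)$. We have
\begin{equation}\label{e:mean}
\E F^2=d!\|f\|^2,\qquad\E|\nabla p_f(Z)|^2=d\,\E F^2.
\end{equation}
All moments of $F$ converge, so $\|f\|$ is bounded. Since $\|F_\infty\|_{L^p}=O(p)$, Lemma \ref{l:Lat} gives $\limsup_j\eta(f)=O(p^{-1/2})$ for every $p$. Hence $\eta(f)\to0$.

Consider a fixed connected $d$-regular network with at least three vertices. Every vertex has at least two neighbours. By Lemma \ref{l:net}, the value tends to $0$ unless every vertex has exactly two. In that case the network is a cycle whose edge multiplicities alternate between some $r$ and $d-r$.

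For $1\le r\le d-1$, let $T_r:(\R^n)^{\otimes r}\to(\R^n)^{\otimes(d-r)}$ be the operator with kernel $f$. A cycle of length $2p$ as above has value $\tr(T_r^*T_r)^p$. Put
$$A_r=\tfrac14\binom dr^2r!\,(d-r)!\;T_r^*T_r.$$
The operators $A_r$ and $A_{d-r}$ have the same nonzero eigenvalues. We now compute cumulants $\kappa_p$ by Wick's formula, for $p\ge2$.

The cumulant $\kappa_{2p}(F)$ is the sum over connected loopless pairings of $2p$ vertices with $d$ legs each. There are $(2p-1)!/2$ cycles on these vertices. For each cycle, and each multiplicity $r$ on one fixed side of it, there are $\binom dr^{2p}(r!(d-r)!)^p$ pairings. Therefore
\begin{equation}\label{e:cumF}
\kappa_{2p}(F)=2^{2p-1}(2p-1)!\sum_r\tr A_r^p+o(1).
\end{equation}

Next,
$$W_j=d^2\sum_i\big|\langle f(i,\cdot),Z^{\otimes(d-1)}\rangle\big|^2.$$
So each copy of $W_j$ consists of a holomorphic and an antiholomorphic vertex, joined by one edge and carrying $d-1$ free legs each. The cumulant $\kappa_p(W_j)$ is $d^{2p}$ times the sum over those pairings of holomorphic with antiholomorphic legs that connect the $p$ copies. In a cycle, the two vertices of each copy are joined by the same number $r$ of edges, and the copies are arranged in one of $(p-1)!$ cyclic orders. Each choice gives $\big(\binom{d-1}{r-1}^2(r-1)!(d-r)!\big)^p$ pairings. As $d\binom{d-1}{r-1}=r\binom dr$,
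\begin{equation}\label{e:cumW}
\kappa_p(W_j)=(p-1)!\sum_r(4r)^p\tr A_r^p+o(1).
\end{equation}
For $p=2$ every connected pairing is a cycle, so \eqref{e:cumW} then holds for every $f$ with no error term.

The traces of the $A_r$ are bounded. Pass to a subsequence along which the $i$-th largest eigenvalue of $A_r$ converges to $\mu_{r,i}$, for all $r$ and $i$. That eigenvalue is $O(1/i)$, so $\tr A_r^p\to\sum_i\mu_{r,i}^p$ for $p\ge2$. Since $\kappa_{2p}(F_\infty)=2^{2p-1}(2p-1)!\sum_i\lambda_i^{2p}$, equality \eqref{e:cumF} yields
$$\sum_{r,i}\mu_{r,i}^p=\sum_i\lambda_i^{2p}\qquad(p\ge2).$$
Hence the nonzero $\mu_{r,i}$ are the nonzero $\lambda_i^2$, with multiplicities. This defines the $r_i$.

By \eqref{e:cumW}, the cumulants of $W_j$ of order at least $2$ converge to those of $W$. The symmetry $\mu_{r,i}=\mu_{d-r,i}$ gives $\sum4r\mu_{r,i}=2d\sum\lambda_i^2$. So by \eqref{e:mean},
$$\E W_j\to d\Big(\sigma^2+2\sum_i\lambda_i^2\Big)=\E W.$$
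As $W$ has an exponential moment, it is determined by its moments. Thus $W_j\to W$ in law.

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{t:comp}}

Fix $t$ and put $g(w)=\gamma\{z:\Phi(z,w)<t\}$. We must show that $g(1)\le g(0)$. Since $\Phi(\zeta z,\zeta w)=\Phi(z,w)+\log|\zeta|$, the function $g$ is radial and $g(0)>0$. It is lower semicontinuous because $\{\Phi<t\}$ is open.

\subsubsection{Step 1: continuity of $g$ at $0$}

Upper semicontinuity of $\Phi$ and dominated convergence give $\int(\Phi(\cdot,w)-\rho)_+\,d\gamma\to0$ as $w\to0$. The submean value inequality in $w$ and rotation invariance give $\int(\Phi(\cdot,w)-\rho)\,d\gamma\ge0$. Hence $\Phi(\cdot,w)\to\rho$ in $L^1(\gamma)$. By homogeneity $\gamma\{\rho=t\}=0$, so $g(w)\to g(0)$.

\subsubsection{Step 2: monotonicity}

Apply Lemma \ref{l:B} to the weight $|z|^2$ on the pseudoconvex domain
$$\{(\tau,z,w):\Phi(z,w)<t,\ |w|<e^{\operatorname{Re}\tau}\},$$
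whose fibres are balanced in $(z,w)$. It shows that
$$H(u)=2\pi\int_0^{e^u}g(r)\,r\,dr$$
is log-concave. By Step 1, the concave function $\log\big(H(u)/(\pi e^{2u})\big)$ tends to the finite limit $\log g(0)$ as $u\to-\infty$. It is therefore nonincreasing. So for almost every $u$,
$$2\pi e^{2u}g(e^u)=H'(u)\le2H(u)\le2\pi e^{2u}g(0).$$
By lower semicontinuity, $g(w)\le g(0)$ for every $w$.

\subsection{Proof of Theorem \ref{t:semi}}

Let $G_j(t)=\PP(\rho_j(Z)<t)$ and $G(t)=\PP(Y<t)$.

Fix $c<c'<c(Y)$. Then $G(t)=o(e^{2c't})$ as $t\to-\infty$. So there are continuity points $t_1<t_2$ of $G$ with $G(t_1)<e^{-2c'(t_2-t_1)}G(t_2)$. The same inequality holds for $G_j$ when $j$ is large. Lemma \ref{l:tail} then gives
$$G_j(t)\le e^{2c'(t-t_1)}\qquad(t\le t_1).$$
Thus the variables $e^{-2c\rho_j(Z)}$, for large $j$, are uniformly integrable, and their expectations converge. Together with Theorem \ref{t:comp}, this proves (1).

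If $c(Y)<\infty$, then $G$ is positive everywhere. It is monotone and is the limit of the $G_j$ on a dense set, so it is log-concave. A chord of $\log G$ with slope $a>2c(Y)$ would give $G(t)=O(e^{at})$ as $t\to-\infty$, contrary to the definition of $c(Y)$. Hence $G(t)\ge G(0)e^{2c(Y)t}$ for $t\le0$, which is (2).

\subsection{Proof of Theorem \ref{t:real}}

By scaling we may assume $\E|P_d(Z)|^{-2c}=1$. Put $B^2=\E|P(X)|^2$. Fix an integer $m>2cd$ and $\delta\in(0,1)$ with $c/(1+d\delta)>s$. Constants below depend only on $d,s,c$.

\subsubsection{Step 1: a random polynomial in $m$ variables}

For $y\in\C^m$, write $y^2=\sum y_i^2$ and
$$\zeta(y)=(\zeta_0,\zeta')=\frac{(1-y^2,\ 2y)}{1+y^2},\qquad\text{so that}\quad\sum_{i=0}^m\zeta_i^2=1.$$
Let $X^{(0)},\dots,X^{(m)}$ be independent copies of $X$, and put
$$U(y)=\sum_i\zeta_i(y)X^{(i)},\qquad Q(y)=(1+y^2)^dP(U(y)).$$
Then $Q$ is a polynomial in $y$ of degree at most $2d$.

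For real $y$, the vector $U(y)$ has the law of $X$. By the equivalence of norms on polynomials of degree at most $2d$ in $m$ variables,
\begin{equation}\label{e:normQ}
\E\|Q\|^2\le C\int_{x\in\R^m,\ |x|\le1/4}\E|Q(x)|^2\,dx\le CB^2.
\end{equation}

\subsubsection{Step 2: the complex integral}

Let $|y|\le\frac12$ and write $\zeta(y)=a+ib$ with $a,b$ real. Then $a\cdot b=0$ and $|a|^2=1+|b|^2$. So $U(y)$ has the law of $X+\sqrt2|b|Z$, with $X$ and $Z$ independent.

We have $y=\zeta'/(1+\zeta_0)$, with $|1+\zeta_0|\ge\frac85$ and $|\zeta'|\le\frac43$. Subtracting the conjugate identity gives $|\operatorname{Im}y|\le2|b|$.

For fixed $X$, the polynomial $z\mapsto P(X+\sqrt2|b|z)$ has leading form $(\sqrt2|b|)^dP_d$. By Theorem \ref{t:comp},
$$\E|Q(y)|^{-2c}\le C|b|^{-2cd}\le C|\operatorname{Im}y|^{-2cd}.$$
Let $J=\int_{|y|\le1/2}|Q|^{-2c}d\vol$. Since $m>2cd$, we obtain $\E J\le C$.

\subsubsection{Step 3: return to real variables}

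For real $x$ with $|x|\le\frac14$, the inequality $|P(U(x))|\le\varepsilon$ implies $|Q(x)|\le2^d\varepsilon$. Average over these $x$, and apply Proposition \ref{p:sub} and Markov's inequality. Then use the Cauchy--Schwarz inequality with \eqref{e:normQ} and Step 2. This gives
\begin{equation}\label{e:small}
\PP(|P(X)|\le\varepsilon)\le C\,\E\Big[\Big(1+\frac{\|Q\|}\varepsilon\Big)^\delta(\varepsilon^{2c}J)^{1/2}\Big]\le C\varepsilon^c\Big(1+\frac B\varepsilon\Big)^\delta.
\end{equation}

It remains to remove $B$. If $\varepsilon\ge B$, the right side is at most $C\varepsilon^c$. If $\varepsilon<B$, take the geometric mean of \eqref{e:small} and Lemma \ref{l:CW} with weights $1/(1+d\delta)$ and $d\delta/(1+d\delta)$. The powers of $B/\varepsilon$ cancel. In both cases
$$\PP(|P(X)|\le\varepsilon)\le C\varepsilon^{c/(1+d\delta)}\qquad(0<\varepsilon\le1).$$
The exponent exceeds $s$, so $\E|P(X)|^{-s}\le C$.

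\subsection{Proof of Theorem \ref{t:chaos}}

On a fixed chaos, $L^2$ convergence of $F$ implies that of $DF$. So the quantities $\E|DF|^{-s}$ and $\sup_\xi|\xi|^\beta|\E e^{i\xi F}|$ are lower semicontinuous in $L^2$, the first by Fatou's lemma. A counterexample to (1) or (2) would therefore give one in which each $F_j=I_d(f_j)$ depends on finitely many variables. We assume this from now on.

By Proposition \ref{p:law}, every subsequence has a further subsequence along which $|\nabla p_{f_j}(Z)|^2$ converges in law to a variable $W$ as described there. Let $0<c<k$. If $\sigma\ne0$, then $W$ has a positive lower bound. Otherwise $W$ dominates a positive multiple of a sum of $l$ independent exponential variables, for some integer $l>c$. In both cases $\E W^{-c}<\infty$.

The polynomial $\nabla F_j$ has degree $d-1$ and leading form $\nabla p_{f_j}$. So Corollary \ref{c:poly} gives (1), and Proposition \ref{p:fourier} gives (2).

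For the original sequence, choose $\beta$ with $\alpha+1<\beta<k/2$. By (2) and dominated convergence,
$$\int_\R(1+|\xi|)^\alpha\,\big|\E e^{i\xi F_j}-\E e^{i\xi F_\infty}\big|\,d\xi\to0.$$
Fourier inversion gives (3).

\subsection{Proof of Theorem \ref{t:rate}}

By the lower semicontinuity just used, it suffices to treat $F=I_d(f)$ in finitely many variables, at the cost of halving $a_d$.

Put $W=|\nabla p_f(Z)|^2/d$, so that $\E W=1$ by \eqref{e:mean}. The fourth moment formula \cite[Lemma 5.2.4]{NPb} gives $\kappa\ge\sum_r\tr(T_r^*T_r)^2$. By \eqref{e:cumW} with $p=2$, it follows that $V=\Var W\le C_d\kappa$. Choose $a_d$ so that the hypothesis implies $s\le1/(24\sqrt V)$.

Let $\tau=2\sqrt V\le\frac1{12}$, $t_1=\log(1-\tau)$, $t_2=\log(1+\tau)$ and $a=1/(3\tau)$. The function $G(t)=\PP(\log W<t)$ is log-concave by Lemma \ref{l:tail}. Chebyshev's inequality gives $G(t_1)\le\frac14$ and $G(t_2)\ge\frac34$, while $a(t_2-t_1)\le1$ and $-at_1\le\frac23$. As in Lemma \ref{l:tail}, we obtain
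$$G(t)\le2e^{at}\qquad(t\le0).$$
Since $2s\le a/2$, this gives $\E W^{-2s}\le3$.

Theorem \ref{t:real}, applied to $\nabla F$ with $c=2s$, now bounds $\E|DF|^{-s}$. Proposition \ref{p:fourier} with $\beta=s/3$ bounds the characteristic function.

\end{document}
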